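\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathfrak h}
\newcommand{\ex}{\mathbf e}
\newcommand{\Wa}{\widetilde W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\WW}{\mathbb W}
\newcommand{\II}{\mathbb I}
\newcommand{\JJ}{\mathbb J}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\lng}{\alpha\ \mathrm{long}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
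\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title{Elliptic $\cD$-modules, Sklyanin algebras for all root systems,
and elliptic localization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Phi$ be an irreducible root system and $E$ an elliptic curve. The
Weyl invariant theta functions of $\Phi$ are the homogeneous coordinates
of a weighted projective space. We prove a Beilinson--Bernstein theorem
for twisted elliptic difference operators on this space, when the shift
has infinite order: taking global sections is an equivalence of
categories exactly when the twist is dominant. The algebras of global
operators are noetherian domains, and we find all their ideals. In type
$A$ they come from the Sklyanin algebra and Belavin's $R$-matrix.
\end{abstract}

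\section{Introduction}
Let $E=\C/\Lambda$, $\Lambda=\Z+\Z\tau$, be an elliptic curve and fix
$\eta\in\C$ of infinite order in $E$. Let $\Phi$ be a reduced irreducible
root system of rank $r$, with Weyl group $W$, coroot lattice $Q$ and dual
Coxeter number $g$. Let $S$ be the graded ring of $W$-invariant theta
functions on $A=Q\otimes E$; thus $S_k$ is spanned by the integrable
affine characters of level $k$. By Looijenga's theorem,
$X=A/W=\operatorname{Proj}S$ is a weighted projective space.

The localization theorem of Beilinson and Bernstein \cite{BB} identifies
modules over an enveloping algebra with $\cD$-modules on a projective
variety. Its version for quantum groups was conjectured by Lunts and
Rosenberg \cite{LR} and established by Tanisaki \cite{T} and by Backelin
and Kremnizer \cite{BK}. These results belong to the rational and the
trigonometric solutions of the Yang--Baxter equation. Our subject is the
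elliptic case. The proof in \cite{BK} tensors with finite dimensional
representations of a Hopf algebra, and this method is not available here.
Outside type $A$ there is not even a non-dynamical elliptic $r$-matrix
\cite{BD} from which to build the algebra that should be localized.

We therefore start from the geometric side. For $u\in\C$ we consider a
sheaf $\cH_u$ of difference-reflection operators on $A$, which should be
thought of as acting on theta functions of level $u/\eta$. It is a twisted
form, without Hecke parameters, of the elliptic double affine Hecke
algebra of Rains \cite{R}. We call its quasi-coherent modules
\emph{elliptic $\cD$-modules} (definition \ref{dmod}). The global section
functor is $\Gamma(M)=H^0(A,M)^W$. It takes values in modules over the
algebra $\cU_u$ of global $W$-invariant difference operators.

Call $u$ \emph{dominant} if $u+j\eta\notin\Lambda$ for all integers
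$j\geq1$, and \emph{singular} if $u+j\eta\in\Lambda$ for an integer
$0<j<g$. Our main result, theorem \ref{loc}, says that for every $\Phi$
\begin{quote}
\emph{$\Gamma$ is an equivalence from elliptic $\cD$-modules of twist $u$
to $\cU_u$-modules if and only if $u$ is dominant.}
\end{quote}
It also gives the exact range of $u$ in which higher cohomology vanishes.

The algebras $\cU_u$ behave like primitive quotients of enveloping
algebras. They are finitely generated noetherian domains of
Gelfand--Kirillov dimension $2r$ (theorem \ref{noeth}), and they have
finite global dimension when $u$ is not singular (corollary \ref{gldim}).
They are simple, except that for $u\equiv k\eta$ or $-(k+g)\eta$,
$k\geq0$, there is one proper non-zero ideal (theorem \ref{simple}). In
particular we get a Borel--Weil theorem: the affine characters of level
$k$ span the unique finite dimensional simple $\cU_{k\eta}$-module. For
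$\Phi=A_{n-1}$ and non-singular $u\notin\Lambda$, the algebra $\cU_u$ is
generated by $n$-fold products of the difference operators of Sklyanin
\cite{Sk} and Hasegawa \cite{H} (section \ref{typeA}). So the $\cU_u$ are
algebras of Sklyanin type for all root systems.

The main new ingredient is proposition \ref{euler}. It gives explicit
difference operators which deform the partial derivatives of the
polynomial ring $S$ and satisfy an elliptic form of Euler's identity. For
differential operators on weighted projective spaces and stacks, where the
usual Euler identity is available, localization is due to Van den Bergh
\cite{V1} and to El Haloui and Rumynin \cite{ER}.

In rank one our results belong to the known theory of Sklyanin quadrics:
see Van den Bergh's translation principle \cite{V2}, and
\cite{SS,SV,RR}. In higher rank the closest work is \cite{R}. There the
sheaves of operators are constructed and shown to be flat, and their
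global sections are studied in type $C$ with a Hecke parameter. Its
introduction names two open difficulties: proving noetherianity, and
controlling global sections when that parameter is absent. We resolve both
for the algebras $\cU_u$. Commuting difference operators that preserve
$S_k$ were constructed by Komori \cite{K}. For the local theory we borrow
residue conditions from \cite{GKV}, the Bruhat filtration from
\cite{KK,R}, and gauges and invariant charts from \cite{R}. We prove the
versions we need.

There are two limitations. The variety $X$ is a weighted projective space
($\mathbf P^r$ in types $A$ and $C$), and we do not construct an elliptic
version of $G/B$. Also, we do not treat $\eta$ of finite order, which is
the analogue of a root of unity.

\section{Generalities}
\subsection{Theta functions}
Put $\ex(t)=e^{2\pi it}$, and write $\equiv$ for congruence modulo
$\Lambda$. Let $\vartheta$ be the odd Jacobi theta function, with
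$\vartheta'(0)=1$. It has simple zeros on $\Lambda$, and
$\vartheta(t+1)=-\vartheta(t)$,
$\vartheta(t+\tau)=-\ex(-t-\tau/2)\vartheta(t)$.

Let $\h=Q\otimes\C$, so that $A=\h/(Q+\tau Q)$. Normalize the invariant
form by $(\alpha^\vee,\alpha^\vee)=2$ for long roots $\alpha$. In the
simply laced case all roots are long. Sums and products over long roots
include both signs. We have
\[
\sum_{\alpha>0}\alpha(z)^2=g(z,z),\qquad
\sum_{\lng}\alpha(z)^2=N(z,z)
\]
for a positive integer $N$. For $m\in\Z$ and $v\in\h$ let $K(m,v)$ be the
space of $Q$-periodic meromorphic functions on $\h$ such that
\[
f(z+\tau\beta)=\ex\bigl((\beta,v)-m(\beta,z)-m\tau(\beta,\beta)/2\bigr)f(z),
\qquad\beta\in Q.
\]
These are the rational sections of a line bundle $\cL(m,v)$ on $A$. Put
$\cL^m=\cL(m,0)$ and $S=\bigoplus_mH^0(A,\cL^m)^W$. The Weyl denominator
$\delta=\prod_{\alpha>0}\vartheta(\alpha(z))$ is an anti-invariant section
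of $\cL^g$. For $p\in\C$ we put
\[
F^p=\prod_{\lng}\vartheta(\alpha(z)+p)\in S_N.
\]

\begin{Thm}[\cite{Lo,BS}]
$S$ is a polynomial ring on homogeneous generators $x_0,\dots,x_r$. Their
degrees $g_i\geq1$ satisfy $g_0=1$ and $\sum g_i=g$.
\end{Thm}

The $x_i$ have no common zero on $A$. We record numerical classes of line
bundles on $A$ by real quadratic forms: $\cL(m,v)$ has class $m(z,z)$, and
a fibre of $\alpha:A\to E$ has class $\alpha(z)^2$. Positive definite
forms give ample bundles, which have no higher cohomology, and positive
semidefinite forms give nef bundles. Since $\C$ is uncountable, a
countable subset of $A$ has an affine neighbourhood on which a given line
bundle is trivial.

We shall use Fujita's theorem \cite[Theorems 1.4.35, 1.8.5]{La}. Let
$\cF$ be coherent and $\mathcal M$ ample on a projective variety. Then for
$c\gg0$ and all nef line bundles $\mathcal P$, the sheaf
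$\cF\otimes\mathcal M^c\otimes\mathcal P$ is globally generated and has no
higher cohomology.

\subsection{The affine Weyl group}
Put $(T_\nu f)(z)=f(z+\eta\nu)$ and $(wf)(z)=f(w^{-1}z)$. The operators
$\sigma=T_\nu w$, with $\nu\in Q$ and $w\in W$, form the affine Weyl group
$\Wa$. Whenever $\sigma$ and $\nu$ occur together they are related in this
way. Note that $\sigma K(m,v)=K(m,wv-m\eta\nu)$. The group $\Wa$ acts on
$A$, and its orbits are Zariski dense because $\eta$ has infinite order.

The reflections are $s=s_{\alpha,j}=T_{j\alpha^\vee}s_\alpha$, $j\in\Z$.
The fixed divisor $Z_s=Z_{\alpha,j}$ of $s$ is the image of the
hyperplanes
\begin{equation}\label{wall}
H:\quad\alpha(z)+j\eta=a+b\tau,\qquad a,b\in\Z,
\end{equation}
which we call the \emph{walls} of $s$. Different reflections have no
common wall. If $\sigma\neq1$ fixes a prime divisor pointwise, then $w$ is
some $s_\alpha$. As $\eta$ has infinite order, $\nu$ is then a multiple of
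$\alpha^\vee$, so $\sigma$ is a reflection. On the wall \eqref{wall} we
have $(sf)(z)=f(z-(a+b\tau)\alpha^\vee)$. Therefore, if $f\in K(m,v)$ has
no pole along $H$,
\begin{equation}\label{onwall}
sf=\ex\bigl(-b(\alpha^\vee,v+mj\eta\alpha^\vee/2)\bigr)f
\quad\text{on }H.
\end{equation}

As simple reflections we take those of $W$ and $s_{\alpha,1}$ for the
highest root $\alpha$. Let $\leq$ be the Bruhat order, and put
$I_\sigma=\sum Z_s$, summed over the reflections $s$ with
$s\sigma<\sigma$. For dominant $\nu$ let $\sigma_\nu$ be the shortest
element of $T_\nu W$. We recall that
\[
I_{\sigma_\nu}=\sum_{\alpha>0}\ \sum_{0<j<\alpha(\nu)}Z_{\alpha,j},
\]
and that every element below $\sigma_\nu$ lies in $WT_\mu W$ for a
dominant $\mu$ strictly below $\nu$ in the dominance order.

\subsection{Vector fields}
\begin{Lem}\label{jac}
There are meromorphic maps $a_i:\h\to\h$ and $c_i:\h\to\C$,
$0\leq i\leq r$, with the following properties. The map $a_i$ is
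$W$-equivariant with components in $K(-g_i,0)$; $\delta a_i$ and
$\delta c_i$ are holomorphic; and
\[
\sum_ig_ix_ia_i=0,\qquad
\frac{\partial\varphi}{\partial x_i}=d\varphi(a_i)+mc_i\varphi
\quad(\varphi\in S_m).
\]
\end{Lem}
\begin{proof}
Consider the square matrix with rows $(g_ix_i,dx_i)$. Under
$z\mapsto z+\tau\beta$ each row acquires the multiplier of $x_i$, and
multiples of the first column are added to the others. So the determinant
is an anti-invariant section of $\cL^g$. It is non-zero, being the
Jacobian of the algebraically independent functions $x_i$ on the total
space of $\cL^{-1}$. By \eqref{onwall} it vanishes on every
$Z_{\alpha,0}$, so it is a constant multiple of $\delta$. Let $(c_i,a_i)$
be the columns of the inverse matrix. The last formula holds for
$\varphi=x_j$, and hence in general.
\end{proof}

\section{Elliptic difference operators}
\subsection{Regular operators}\label{regsec}
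An \emph{operator of twist $u$ and degree $m$} is a finite sum
$P=\sum f_\sigma\sigma$ with $f_\sigma\in K(m,u\nu)$. If $P'$ has twist
$u+m\eta$ and degree $m'$, then $P'P$ has twist $u$ and degree $m+m'$. For
the wall \eqref{wall} put
\[
\chi_H(u,\nu)=\ex\bigl(ub(\alpha^\vee,\nu-j\alpha^\vee/2)\bigr).
\]

\begin{defi}
$P$ is \emph{regular} at a point of $A$ if the following holds near the
points of $\h$ above it. The only poles of the $f_\sigma$ are simple poles
along walls, and along a wall $H$ of $s$ the functions
$f_\sigma+\chi_H(u,\nu)f_{s\sigma}$ have no pole. The regular operators
form a quasi-coherent sheaf $\cH_u(m)=\cL^m\otimes\cH_u$ of left
$\cO_A$-modules.
\end{defi}

The twist can be removed along any orbit. A \emph{gauge} for $u$ is a
family $\gamma_\sigma=\gamma_\nu\in K(0,u\nu)$, with no zero or pole along
a wall, such that $\sigma\mapsto\gamma_\sigma\sigma$ is multiplicative and
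\begin{equation}\label{gauge}
\gamma_{j\alpha^\vee}=\ex\bigl(ubj(\alpha^\vee,\alpha^\vee)/2\bigr)
\quad\text{on each wall \eqref{wall}}.
\end{equation}
By \eqref{onwall} we then have
$\gamma_{s\sigma}=\chi_H(u,\nu)^{-1}\gamma_\sigma$ on $H$. To construct
gauges, define $(t)_n$ for $n\in\Z$ by $(t)_0=1$ and
$(t)_{n+1}=(t)_n\vartheta(t+n\eta)$, and put
\begin{equation}\label{gamma}
\gamma_\nu=\prod_{\lng}
\frac{(\alpha(z)+p-u/N)_{\alpha(\nu)}}{(\alpha(z)+p)_{\alpha(\nu)}},
\qquad p,\ p-u/N\notin\Z\eta+\Lambda.
\end{equation}
Multiplicativity is clear. The relation $(\gamma_ss)^2=1$ and
\eqref{onwall} give \eqref{gauge} up to sign. The sign is right because
both sides are meromorphic in $u$ and equal $1$ at $u=0$. Given an orbit,
all but countably many $p$ make every $\gamma_\nu$ finite and non-zero on
it. We then call $\gamma$ \emph{good} on the orbit.

\begin{Lem}\label{test}
Let $P$ have twist $u$ and degree $m$. Let $k\in\Z$ and let $\gamma$ be a
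gauge for $u-k\eta$ which is good on $\Wa z$. Put
\[
P^\flat=\sum f_\sigma\gamma_\sigma^{-1}\sigma:\ K(k,0)\to K(k+m,0).
\]
If $P$ is regular at $z$, then $P^\flat\varphi$ is holomorphic at $z$
whenever the $\sigma\varphi$ with $f_\sigma\neq0$ are. Conversely, if
$P^\flat\varphi$ is holomorphic at $z$ for all $\varphi$ holomorphic on
$\Wa z$, then $P$ is regular at $z$.
\end{Lem}
\begin{proof}
Put $\varphi_\sigma=\gamma_\sigma^{-1}\sigma\varphi$. By \eqref{onwall},
$\varphi_{s\sigma}=\chi_H(u,\nu)\varphi_\sigma$ on a wall $H$ of $s$. So
for regular $P$ the poles of $\sum f_\sigma\varphi_\sigma$ cancel in
pairs.

For the converse, take $\varphi$ holomorphic and non-zero on the orbit and
put $h_\sigma=f_\sigma\varphi_\sigma$. Let $R$ be the ring of rational
functions holomorphic on the orbit, and let $Z$ be a prime divisor through
$z$. Then $\sum h_\sigma\,\sigma\psi$ has no pole along $Z$, for every
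$\psi\in R$. This property persists when each $h_\sigma$ is multiplied by
$\sigma\psi_0-\sigma'\psi_0$, for fixed $\sigma'$ and $\psi_0\in R$. That
operation removes the term $\sigma'$.

Fix $\sigma$. Unless $\sigma'\sigma^{-1}$ fixes $Z$ pointwise, we can
choose $\psi_0$ so that $h_\sigma$ is multiplied by a unit along $Z$. If
$Z$ lies in no $Z_s$ we can thus remove all other terms, and $h_\sigma$
has no pole. If $Z\subset Z_s$, we are left with $h_\sigma$ and
$h_{s\sigma}$, multiplied by units that agree on $Z$. Apply the operation
once more, with $\sigma'=s\sigma$ and $\sigma\psi_0$ a local equation of
$Z$. This shows that $h_\sigma$ has at most a simple pole, and the same
holds for $h_{s\sigma}$. Taking $\psi=1$ in the two-term sum then shows
that $h_\sigma+h_{s\sigma}$ has no pole.
\end{proof}

Let $e_+,e_-\in\C W$ be the symmetrizing and antisymmetrizing idempotents.
We identify a difference operator $\sum f_\nu T_\nu$ with
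$\sum f_\nu T_\nu e_+$. Its residue condition along a wall of
$s_{\alpha,j}$ involves $f_\nu$ and $f_{\nu'}$, where
$\nu'=s_\alpha\nu+j\alpha^\vee$. If $\nu'=\nu$, the condition says that
$f_\nu$ has no pole.

\begin{defi}
$\cE_u(m)$ is the sheaf on $X$ of $W$-invariant regular difference
operators of twist $u$ and degree $m$. We put $\cU_u=H^0(X,\cE_u(0))$.
\end{defi}

\begin{Cor}\label{basic}
$1)$ If $P'$ is regular at $z$, and $P$ is regular at $\sigma^{-1}z$ for
all $\sigma$ in the support of $P'$, then $P'P$ is regular at $z$. In
particular $\cU_u$ is an algebra.

$2)$ The operator $\delta^{-1}e_-$ is regular. Hence a $W$-invariant
difference operator $P$ is regular on $A$ if $\delta P$ is.

$3)$ Up to isomorphisms compatible with products, the sheaves $\cH_u(m)$
depend only on $u$ modulo $\Lambda$.

$4)$ The map $\sum f_\nu T_\nu\mapsto\delta^{-1}(\sum T_{-\nu}f_\nu)\delta$
is an anti-isomorphism $\cU_u\to\cU_{-u-g\eta}$.
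\end{Cor}
\begin{proof}
Part $1)$ follows from lemma \ref{test}, as
$(P'P)^\flat=P'^\flat P^\flat$. Part $2)$ follows from the definition and
$P=(\delta^{-1}e_-)(\delta P)$. For $3)$, note that $\gamma_\nu=1$ is a
gauge for $1$ and $\gamma_\nu=\ex((\nu,z)+\eta(\nu,\nu)/2)$ is a gauge for
$\tau$. Both are good everywhere, and we multiply $f_\sigma$ by
$\gamma_\sigma$.

For $4)$, put $P^*=\sum\sgn(w)\sigma^{-1}f_\sigma$ for $P$ of degree zero.
It has twist $-u$, and we claim that it is regular on $A$ if $P$ is. Using
the gauges $\gamma$ and $\gamma^{-1}$ on each orbit, we may assume $u=0$.
If $f$ has a simple pole along $Z_s$, then $f+sf$ has none. So
$f_\sigma-sf_{s\sigma}$ has no pole along $Z_s$. Applying $\sigma^{-1}$
gives the residue condition for the terms $\sigma^{-1}$ and
$(s\sigma)^{-1}$ of $P^*$. Finally $e_+^*=e_-$, and we use $2)$.
\end{proof}

\subsection{Global sections}
\begin{Lem}\label{bruhat}
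If $P$ is a local section of $\cH_u(m)$ and $\sigma$ has maximal length in
its support, then $f_\sigma$ is a section of $\cL(m,u\nu)(I_\sigma)$.
Conversely, given $\sigma$ and an orbit, there is an operator
$\partial_\sigma$ of twist $u$ and degree $0$, regular on the orbit and
supported on $\{\sigma'\leq\sigma\}$, whose $\sigma$-coefficient generates
$\cL(0,u\nu)(I_\sigma)$ on the orbit.
\end{Lem}
\begin{proof}
A pole of $f_\sigma$ along $Z_s$ forces $f_{s\sigma}\neq0$, hence
$s\sigma<\sigma$. For the converse choose a good gauge. For a simple
reflection $s$ let $h_s$ be an equation of $Z_s$ near the orbit, and put
$\partial_s=h_s^{-1}(1-\gamma_ss)$. Multiply these operators along a
reduced word for $\sigma$.
\end{proof}

Order $Q$ by height and then lexicographically. This total order is
additive and refines the dominance order, and every element has finitely
many dominant predecessors. The \emph{leading term} $f_\nu T_\nu$ of an
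invariant difference operator is the one with largest $\nu$. This $\nu$ is
dominant, and $f_\nu$ is invariant under its stabilizer $W_\nu$. For
dominant $\nu$ put
\[
\Delta_\nu=\sum_{\alpha>0}\ \sum_{0\leq j<\alpha(\nu)}Z_{\alpha,j},\qquad
\cN_\nu=\cL(0,u\nu)(\Delta_\nu),\qquad R_\nu=H^0(A,\cN_\nu)^{W_\nu}.
\]

\begin{Prop}\label{glob}
$1)$ $H^i(X,\cE_u(m))=0$ for $i>0$ and $m>-g$.

$2)$ The leading terms of elements of $\cU_u$ are exactly the $fT_\nu$
with $\nu$ dominant and $0\neq f\in R_\nu$.

$3)$ $\sum_ix_iH^0(X,\cE_u(-g_i))$ has codimension at most one in $\cU_u$.
\end{Prop}
\begin{proof}
Let $f_\nu T_\nu$ be the leading term of a local section of $\cE_u(m)$.
Suppose $f_\nu$ has a pole along $Z_{\alpha,j}$, $\alpha>0$. Then
$\nu'=\nu-(\alpha(\nu)-j)\alpha^\vee$ differs from $\nu$ and lies in the
support, and so does $s_\alpha\nu'=\nu-j\alpha^\vee$. Hence
$0\leq j<\alpha(\nu)$. So $f_\nu$ is a section of $\cL^m\otimes\cN_\nu$,
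and a fortiori of
\[
\cN^+_{\nu,m}=\cL(m,u\nu)(\operatorname{div}\delta+I_{\sigma_\nu}).
\]
Conversely, let $f\neq0$ be a $W_\nu$-invariant section of $\cN^+_{\nu,m}$
near a $W$-orbit. By lemma \ref{bruhat}, $\delta f$ is the
$\sigma_\nu$-coefficient of $h\partial_{\sigma_\nu}$, for a section $h$ of
$\cL^{m+g}$ holomorphic on that $W$-orbit. The operator
$\delta^{-1}e_-h\partial_{\sigma_\nu}e_+$ is invariant and regular there,
and its leading term is $|W_\nu||W|^{-1}fT_\nu$.

Thus the two line bundles have the same $W_\nu$-invariant sections.
Moreover $\cE_u(m)$ has an exhaustive filtration whose $\nu$-th
subquotient has cohomology $H^i(A,\cN^+_{\nu,m})^{W_\nu}$. The class of
$\cN^+_{\nu,m}$ is
\[
(m+g)(z,z)+\sum_{\alpha(\nu)\geq2}(\alpha(\nu)-1)\,\alpha(z)^2.
\]
It is ample for $m>-g$, which proves $1)$ and $2)$. For $m=-g$ it is nef,
so by Serre duality $H^r$ vanishes unless the class is zero. Since $Q$
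contains no minuscule coweight, this forces $\nu=0$. Hence
$\dim H^r(X,\cE_u(-g))\leq1$.

The Koszul complex of $x_0,\dots,x_r$ is locally split exact on $A$.
Tensoring it with $\cH_ue_+$ and taking invariants gives an exact sequence
\[
0\to\cE_u(-g)\to\dots\to\textstyle\bigoplus_i\cE_u(-g_i)\to\cE_u(0)\to0.
\]
Its $r$ middle terms are acyclic by $1)$. So the quotient of $\cU_u$ by
the subspace in $3)$ is $H^r(X,\cE_u(-g))$.
\end{proof}

\begin{Thm}\label{noeth}
For every $u$, the algebra $\cU_u$ is a finitely generated, left and right
noetherian domain of Gelfand--Kirillov dimension $2r$.
\end{Thm}
\begin{proof}
Leading terms multiply, so $\cU_u$ is a domain. Its associated graded ring
is $R=\bigoplus R_\nu T_\nu$. We show that graded right ideals of $R$ are
finitely generated, adapting the method of \cite{AV,Ch}.

We have $\cN_{\mu+\nu}=\cN_\mu\otimes T_\mu\cN_\nu$. The class
$\sum_{\alpha>0}\alpha(\nu)\alpha(z)^2$ of $\cN_\nu$ is ample for
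$\nu\neq0$, because $\Phi$ is irreducible. The stabilizer in $W_\nu$ of a
point $z$ acts by the same character on the fibres of $\cN_\nu$ at all
points $z+t\nu$, $t\in\C$. So $\cN_{c\nu}$ descends to $A/W_\nu$ when
$|W|$ divides $c$. By Fujita's theorem, $R_{c\nu}$ has no base points for
large such $c$. Hence we can choose positive multiples
$\varpi_1,\dots,\varpi_r\in Q$ of the fundamental coweights such that the
$R_{\varpi_j}$ have no base points.

For $J\subset\{1,\dots,r\}$ let $Q_J$ be the monoid generated by the
$\varpi_j$, $j\in J$, ordered coordinatewise. Let $R_J\subset R$ be the
corresponding subring. For a coherent sheaf $\cF$ on $A$ consider the
right $R_J$-module
\[
M_J(\cF)=\bigoplus_{\nu\in Q_J}H^0(A,\cF\otimes\cN_\nu).
\]
We prove by induction on $|J|$ that each graded submodule $L$ of
$M=M_J(\cF)$ is finitely generated. This is clear for empty $J$.

Let $\pi:A\to Y$ be the quotient by the pointwise stabilizer of $Q_J$ in
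$W$. For $\nu\in Q_J$ the bundle $\cN_\nu$ is generated by invariant
sections, so it descends to a bundle $\bar\cN_\nu$ on $Y$. If all
coordinates of $\nu$ are positive, then $R_\nu=H^0(Y,\bar\cN_\nu)$. The
space $L_\nu$ generates a subsheaf $\cG_\nu\otimes\bar\cN_\nu$ with
$\cG_\nu\subset\pi_*\cF$. The $\cG_\nu$ increase with $\nu$, so they equal
a fixed $\cG$ for all $\nu\geq\nu_0$. Apply Fujita's theorem to the kernel
of $L_{\nu_0}\otimes\cO_Y\to\cG\otimes\bar\cN_{\nu_0}$. It gives $\nu_1$
with $L_{\geq\nu_1}\subset L_{\nu_0}R_J$. On the other hand,
$M/M_{\geq\nu_1}$ embeds in the sum over $j\in J$ of quotients of $M$ in
which the $j$-th coordinate is bounded. Each of these has a finite
filtration with subquotients of the form $M_{J\setminus\{j\}}(\cF')$. By
induction $L/L_{\geq\nu_1}$ is finitely generated, and therefore so is
$L$.

For $J=\{1,\dots,r\}$, the dominant elements of $Q$ form a finite disjoint
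union of translates of $Q_J$. So $R$ embeds in a finite sum of modules
$M_J(\cF)$, and its graded right ideals are finitely generated. It follows
that $\cU_u$ is right noetherian, and that $R$ and $\cU_u$ are finitely
generated algebras. Corollary \ref{basic} $4)$ gives the left noetherian
property. Finally $\dim R_\nu\leq\chi(\cN_\nu)$ for $\nu\neq0$, with
equality for strictly dominant $\nu$. Here $\chi(\cN_\nu)$ is a non-zero
homogeneous polynomial of degree $r$ in $\nu$. So $R$ and $\cU_u$ have
growth of degree $2r$.
\end{proof}

\subsection{The Euler identities}
Put $F=F^\eta\in S_N$ and $F_i=\partial F/\partial x_i\in S$. For a long
root $\alpha$ put
\[
\kappa^v_\alpha(z)=\frac{\vartheta(\alpha(z)+\eta-v)}{\vartheta(\alpha(z)+\eta)}
\in K(0,v\alpha^\vee),\qquad
b_{i\alpha}=\delta\cdot\alpha(a_i)\in H^0(A,\cL^{g-g_i}).
\]
With $u'=u+g\eta$, define
\begin{align*}
D_i&=\frac1\delta\sum_{\lng}\kappa^u_\alpha\,b_{i\alpha}\,T_{\alpha^\vee}
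+\vartheta(u)\frac{F_i}{F},\\
D_i'&=\frac1\delta\sum_{\lng}\kappa^{u'}_\alpha\,
T_{\alpha^\vee}\circ b_{i\alpha}+\vartheta(u')\frac{F_i}{F}.
\end{align*}

\begin{Prop}\label{euler}
$D_i$ is a global section of $\cE_u(-g_i)$, and $D_i'$ is a global section
of $\cE_{u+g_i\eta}(-g_i)$. In $\cU_u$ we have
\begin{align}
\sum_ig_i\,x_iD_i&=N\vartheta(u),\label{E1}\\
\sum_ig_i\,D_i'x_i&=N\vartheta(u+g\eta).\label{E2}
\end{align}
\end{Prop}
\begin{proof}
Both operators are $W$-invariant. Their twists and degrees are as stated,
since
$T_{\alpha^\vee}(b_{i\alpha})\in K(g-g_i,-(g-g_i)\eta\alpha^\vee)$. By
corollary \ref{basic} $2)$ it suffices to show that $\delta D_i$ and
$\delta D_i'$ are regular.

Their only poles are simple poles along the walls
$H:\alpha(z)+\eta=a+b\tau$, with $\alpha$ long. Along $H$ only the
coefficients $f_0$ and $f_{\alpha^\vee}$ have a pole. So we must check
that $f_0+\ex(-vb)f_{\alpha^\vee}$ has none, where $v$ is the twist. Take
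residues with respect to $\alpha(z)$. By lemma \ref{jac} the residue of
$\delta F_i/F$ is $b_{i\alpha}$. The residue of $\kappa^u_\alpha$ is
$-\vartheta(u)\ex(bu)$. This settles $D_i$. Next,
$s_\alpha b_{i\alpha}=b_{i\alpha}$, so \eqref{onwall} gives
\[
T_{\alpha^\vee}(b_{i\alpha})=s_{\alpha,1}(b_{i\alpha})
=\ex(-b(g-g_i)\eta)\,b_{i\alpha}\quad\text{on }H.
\]
The two residues for $\delta D_i'$ are therefore
$\vartheta(u')b_{i\alpha}$ and
$-\vartheta(u')\ex(b(u+g_i\eta))b_{i\alpha}$, as required.

In both identities the coefficient of $T_{\alpha^\vee}$ vanishes, because
$\sum g_ix_ib_{i\alpha}=0$. The remaining term is computed by
$\sum g_ix_iF_i=NF$.
\end{proof}

\begin{Rem}
Let $u=k\eta$ and $\varphi\in S_k$. Expanding in $\eta$ and using lemma
\ref{jac}, one finds
$D_i\varphi=N\eta\,\partial\varphi/\partial x_i+O(\eta^2)$. So \eqref{E1}
deforms the identity $\sum g_ix_i\partial\varphi/\partial x_i=k\varphi$.
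\end{Rem}

\subsection{Ideals}
Fix $u$. For $k,l\in\Z$ put $\WW_{lk}=H^0(X,\cE_{u+k\eta}(l-k))$. Then
$\WW=\bigoplus\WW_{lk}$ is an algebra under matrix multiplication, with
idempotents $1_k\in\WW_{kk}=\cU_{u+k\eta}$. Note that
$S_{l-k}\subset\WW_{lk}$. Iterating \eqref{E1} and \eqref{E2} gives, for
every $n$,
\begin{align}
1_l&\in\sum_{k\leq-n}S_{l-k}\WW_{kl}
&&\text{if }u+j\eta\notin\Lambda\text{ for all }j\leq l,\label{down}\\
1_l&\in\sum_{k\geq n}\WW_{lk}S_{k-l}
&&\text{if }u+j\eta\notin\Lambda\text{ for all }j\geq l+g.\label{up}
\end{align}
If $u=0$, then $\WW_{lk}$ maps $S_k$ to $S_l$, by lemma \ref{test} with
$\gamma=1$.

\begin{Prop}\label{ideals}
$1)$ A non-zero ideal $\II\subset\WW$ contains $1_l$ whenever the
hypotheses of both \eqref{down} and \eqref{up} hold.

$2)$ Let $u=0$ and let $\JJ$ be the ideal generated by the $1_l$,
$-g<l<0$. Then $\WW_{lk}/\JJ_{lk}\cong\Hom(S_k,S_l)$ for $k,l\geq0$.

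$3)$ If $u$ is dominant, the ideal generated by $1_0$ contains $1_l$ for
all $l\geq0$.
\end{Prop}
\begin{proof}
$1)$ Let $\hat\II$ be the ideal generated by $\II$ in
$\bigoplus_{k,l}H^0(A,\cH_{u+k\eta}(l-k))$, so that $e_+\hat\II e_+=\II$.
Choose $0\neq P\in\hat\II_{l_0k_0}$ with support as small as possible,
over all $l_0$ and $k_0$. Suppose the support contains
$\sigma\neq\sigma'$. Choose sections $\varphi,\psi$ of a power of $\cL$
with $\sigma(\varphi/\psi)\neq\sigma'(\varphi/\psi)$. Write
$\sigma(\varphi/\psi)=\varphi_1/\psi_1$, with $\varphi_1,\psi_1$ sections
of another power. Then $\psi_1P\varphi-\varphi_1P\psi$ is non-zero and has
smaller support. Hence $P=f\sigma$, with $f$ holomorphic.

Operators with holomorphic coefficients are regular, and $\cL(m,v)$ has no
base points for $m\geq2$. Let $k\leq k_0-2$ and consider the products
\[
hT_\mu\cdot P\cdot h'(T_\mu\sigma)^{-1}\in\hat\II_{l_0+2,k},
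\qquad\mu\in Q,\quad h,h'\text{ holomorphic}.
\]
They are sections of $\cL^{l_0+2-k}$. They have no common zero, because
the orbits of $Q$ are dense. It follows that $\hat\II_{l'k}$ contains
$H^0(A,\cL^{l'-k})$ for $l'\gg0$, and so $S_{l'-k}\subset\II_{l'k}$.

Now write $1_l=1_l\cdot1_l$. Expand the right factor by \eqref{down},
using finitely many $k\leq k_0-2$. Then expand the left factor by
\eqref{up}, with $n$ sufficiently large. Every term lies in some
$\WW_{ll'}S_{l'-k}\WW_{kl}\subset\II$.

$2)$ The ideal $\JJ$ annihilates $S$. Since $0<g_i<g$, proposition
\ref{glob} $3)$ gives $\WW_{00}=\C\oplus\JJ_{00}$. Starting from $1_k$,
$k\geq0$, apply \eqref{E1} for as long as the intermediate index is
positive. The process stops at indices in $(-g,0]$. So modulo $\JJ$ we
have $1_k=\sum_ay^k_aP^k_a$, where $(y^k_a)$ is a basis of $S_k$ and
$P^k_a\in\WW_{0k}$. Acting on $S_k$, we see that the $P^k_a$ induce the
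dual basis. Now $\WW_{lk}=1_l\WW_{lk}1_k$ is spanned modulo $\JJ$ by the
$y^l_bP^k_a$, and these act as a basis of $\Hom(S_k,S_l)$.

$3)$ If $u\notin\Z\eta+\Lambda$, use $1)$. Otherwise $u\equiv k\eta$ with
$k\geq0$. By corollary \ref{basic} $3)$ and a shift of indices, we may
take $u=0$ and consider the ideal generated by $1_k$. It contains $\JJ$ by
$1)$. As $x_0^k\in S_k$ is non-zero, it contains all $1_l$, $l\geq0$, by
$2)$.
\end{proof}

\begin{Thm}\label{simple}
If $k\geq0$, then $\cU_{k\eta}$ has exactly one proper non-zero ideal, and
the quotient is $\End(S_k)$. The same holds for $\cU_{-(k+g)\eta}$, with
quotient $\End(S_k^*)$. For all other $u$ modulo $\Lambda$, the algebra
$\cU_u$ is simple.
\end{Thm}
\begin{proof}
An ideal of $\WW_{kk}$ is the $(k,k)$-component of the ideal it generates
in $\WW$. Apply proposition \ref{ideals} $1)$ and $2)$, corollary
\ref{basic} $4)$, and the fact that $\cU_u$ is infinite dimensional.
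\end{proof}

\subsection{Type $A$}\label{typeA}
This section explains the name Sklyanin algebra, and section \ref{sec4}
does not depend on it. Let $\Phi=A_{n-1}$, so that
$\h=\{z\in\C^n:\sum z_k=0\}$, $g=n$ and all $g_i=1$. Let $\epsilon_k$ be
the orthogonal projection to $\h$ of the $k$-th basis vector. The
definition of regularity, lemma \ref{test} and corollary \ref{basic}
$1)$, $2)$, $4)$ apply without change to operators whose shifts lie in one
coset of $Q$ in the coweight lattice.

Let $\cV_u$ be the space of invariant regular operators
$\sum f_kT_{\epsilon_k}$ of twist $u$ and degree $0$. Let $\Theta_u$ be
the $n$-dimensional span of the functions
$\prod_{i=1}^n\vartheta(t-t_i)$ with $\sum t_i=u$. The operators
\[
\sum_k\frac{\varphi(z_k)}{\prod_{l\neq k}\vartheta(z_k-z_l)}\,T_{\epsilon_k},
\qquad\varphi\in\Theta_u,
\]
are invariant and regular, of twist $u$ and degree $-1$. They form a space
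$\cY_u$.

\begin{Prop}\label{skl}
If $u\notin\Lambda$, then $\cV_u=S_1\cY_u$ and $\dim\cV_u=n^2$. If $u$ is
not singular, then $\cU_u=\sum_{j\geq0}\cV_u^{\,nj}$.
\end{Prop}
\begin{proof}
We use the classical fact that, for a basis $(\varphi_a)$ of $\Theta_u$,
the determinant $\det(\varphi_a(t_k))$ is a non-zero multiple of
$\vartheta(\sum t_k-u)\prod_{k<l}\vartheta(t_k-t_l)$.

Let $\Omega_m$ be the set of sums of $m$ of the $\epsilon_k$, with
repetitions allowed. It has $d=\binom{m+n-1}{m}$ elements. Assume that
$u-j\eta\notin\Lambda$ for $0\leq j<m$. By the determinant formula, each
factor of $\cY^m=\cY_{u-(m-1)\eta}\cdots\cY_u$ spans the $T_{\epsilon_k}$
over the field of meromorphic functions. So there are
$Y_1,\dots,Y_d\in\cY^m$ which form a basis, over that field, of the
operators supported on $\Omega_m$.

Take any $d$ regular operators of twist $u$ supported on $\Omega_m$. By
the residue conditions, the determinant of their coefficients has poles
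bounded by $Z=\sum Z_{\alpha,j}$. Here the sum is over the unordered pairs
of distinct elements $\nu$, $s_\alpha\nu+j\alpha^\vee$ of $\Omega_m$. For
each $\alpha>0$ there are $\binom{m+n-1}{n}=dm/n$ such pairs, so $Z$ has
class $dm(z,z)$. The determinant of the $Y_i$ is thus a non-zero section
of the numerically trivial bundle $\cL^{-dm}(Z)$, and it vanishes nowhere.
By Cramer's rule, every invariant regular operator of degree $0$ supported
on $\Omega_m$ lies in $\bigoplus S_mY_i\subset S_1^m\cY^m$. The case $m=1$
is the first assertion.

Suppose also that $u+n\eta\notin\Lambda$. A non-zero element of the kernel
of $\cY_{u+\eta}\otimes S_1\to\cV_u$ would force
$\det\varphi_a(z_k-\frac{n-1}{n}\eta)=0$ for a basis of $\Theta_{u+\eta}$.
This contradicts the determinant formula. Hence
$S_1\cY_u=\cY_{u+\eta}S_1$.

If $-u-n\eta$ is dominant, this relation holds at all twists $u-j\eta$,
$j\geq1$, and it gives $S_1^m\cY^m=\cV_u^{\,m}$. Since $Q$ is the
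increasing union of the $\Omega_{nj}$, the second assertion follows in
this case. Otherwise $u$ is dominant, and we apply corollary \ref{basic}
$4)$ followed by $z\mapsto-z$.
\end{proof}

\begin{Rem}
Consider Hasegawa's $L$-operator for Belavin's $R$-matrix
\cite[Theorem 1]{H}, with $\hbar=\eta$, $c=u/\eta$ and spectral parameter
$v$. By Lagrange interpolation its entries span the same space as the
operators
\[
\sum_k\varphi(z_k)\,\frac{\vartheta(y-z_k-v)}{\vartheta(v)}
\prod_{l\neq k}\frac{\vartheta(y-z_l)}{\vartheta(z_k-z_l)}\,T_{\epsilon_k},
\qquad y\in\C,\ \varphi\in\Theta_{u+v}.
\]
These lie in $\cV_u$, and their residues at $v=0$ span $S_1\cY_u$. So they
span $\cV_u$ if $u\notin\Lambda$. For $n=2$ they are Sklyanin's operators
\cite{Sk}.
\end{Rem}

\section{Elliptic $\cD$-modules}\label{sec4}
\subsection{The category}
The only $\Wa$-stable open subsets of $A$ are $\emptyset$ and $A$, so we
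use limits of open sets. Let $G\in S$ be non-zero and homogeneous of
positive degree. For a finite non-empty $W$-stable set $\Sigma\subset Q$
put $G_\Sigma=\prod_{\nu\in\Sigma}T_\nu G\in S$. The \emph{chart} $V_G$ is
the limit of the affine open sets $\{G_\Sigma\neq0\}$. Thus for a
quasi-coherent sheaf $M$ on $A$,
\[
M(V_G)=\varinjlim_\Sigma M(\{G_\Sigma\neq0\}).
\]
This is exact in $M$. We have $V_G\cap V_{G'}=V_{GG'}$, and $\cH_u(V_G)$
is a ring by corollary \ref{basic}.

\begin{defi}\label{dmod}
An \emph{elliptic $\cD$-module of twist $u$} is a quasi-coherent sheaf $M$
on $A$ together with an action of $\cH_u(V)$ on $M(V)$ for each chart $V$.
These actions must extend those of $\cO(V)$ and be compatible with
restriction. We write $\cC_u$ for the resulting abelian category.
\end{defi}

For $p_0,\dots,p_r\in\C$ put
$G_i=F^{p_i}F^{p_i+\eta}F^{p_i-u/N}F^{p_i+\eta-u/N}$. Choose the $p_i$ one
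after another outside countable sets. Then for all $\nu_0,\dots,\nu_i$ the
common zeros of $T_{\nu_0}G_0,\dots,T_{\nu_i}G_i$ have codimension greater
than $i$. So the sets $\{(G_i)_\Sigma\neq0\}$, $0\leq i\leq r$, cover $A$
for each $\Sigma$. We call the $V_{G_i}$ a \emph{standard cover}. It is
faithfully flat, so morphisms of quasi-coherent sheaves can be glued along
it. Passing to the limit over $\Sigma$ shows that its \v Cech complex
computes $H^*(A,M)$. The gauge \eqref{gamma} with $p=p_i$ is invertible on
$V_{G_i}$.

Let $M\in\cC_u$ and put $M(k)=\cL^k\otimes M$. On a chart we have
\[
\cH_{u+k\eta}(l-k)(V)=
\cL^l(V)\otimes_{\cO(V)}\cH_u(V)\otimes_{\cO(V)}\cL^{-k}(V),
\]
and these operators map $M(k)(V)$ to $M(l)(V)$. In particular
$M\mapsto M(k)$ is an equivalence $\cC_u\to\cC_{u+k\eta}$. Global
operators act on the \v Cech complex. So $\bigoplus_kH^i(A,M(k))^W$ is a
$\WW$-module for each $i$.

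We put $\Gamma(M)=H^0(A,M)^W$ and $\cD_u=\cH_ue_+\in\cC_u$. An element of
$\Gamma(M)$ defines compatible maps $\cH_u(V)e_+\to M(V)$. Hence
\[
\Gamma=\Hom_{\cC_u}(\cD_u,\ ),\qquad\Gamma(\cD_u)=\cU_u.
\]

\begin{Lem}\label{detect}
If $M\in\cC_u$ and $\Gamma(M(l))=0$ for all $l\geq0$, then $M=0$.
\end{Lem}
\begin{proof}
Localizing at the elements $G_\Sigma\in S$ gives $e_+M(k)(V_G)=0$, for all
$k\in\Z$ and all charts $V_G$. Let $B=\bigoplus_k\cL^k(\{G\neq0\})$. This
is the coordinate ring of a smooth variety, and it is finite over the
regular ring $B^W=S[G^{-1}]$. So it is projective over $B^W$.

Choose homogeneous dual bases, and express the functionals by means of the
trace form. We obtain $h_j\in B$ and rational sections $h_j'$ with
$\sum h_je_+h_j'=1$, such that each $e_+h_j'$ preserves $B$. These
operators are supported on $W$, so their regularity does not depend on the
twist. By lemma \ref{test} they are regular on $\{G\neq0\}$. They map
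$M(V_G)$ into spaces $e_+M(k)(V_G)=0$. Thus $M(V_G)=0$ for all $G$, and
$M=0$.
\end{proof}

\subsection{Localization}
\begin{Thm}\label{loc}
$1)$ We have $H^i(A,M)^W=0$ for all $M\in\cC_u$ and all $i>0$ if and only
if $u+j\eta\notin\Lambda$ for all $j\geq g$.

$2)$ The functor $\Gamma:\cC_u\to\cU_u\text{-}\mathrm{mod}$ is an
equivalence if and only if $u$ is dominant.
\end{Thm}
\begin{proof}
$i)$ \emph{Vanishing.} Assume the condition in $1)$. Let $i>0$ and
$\xi\in H^i(A,M)^W$. The set $\{x_j\neq0\}$ is affine, so a power of each
$x_j$ kills $\xi$. Therefore $S_k\xi=0$ for $k\gg0$. By \eqref{up} with
$l=0$ we get $\xi=0$.

\smallskip\noindent
$ii)$ \emph{Equivalence.} Let $u$ be dominant. By $i)$ the functor
$\Gamma$ is exact, and it commutes with direct sums. Suppose that
$\Gamma(M)=0$. Then $1_0$ annihilates the $\WW$-module
$\bigoplus_l\Gamma(M(l))$. By proposition \ref{ideals} $3)$, so does every
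$1_l$ with $l\geq0$. Lemma \ref{detect} now gives $M=0$. Thus $\cD_u$ is a
compact projective generator of the cocomplete abelian category $\cC_u$,
and $\Gamma$ is an equivalence.

\smallskip\noindent
$iii)$ \emph{Necessity.} Let $u=-j\eta$ with $j\geq1$. By lemma
\ref{test}, $\cL^{-j}$ is an object of $\cC_u$, and $\Gamma(\cL^{-j})=0$.
If $j\geq g$, then by Serre duality $H^r(A,\cL^{-j})^W$ is dual to the
space of anti-invariant sections of $\cL^j$. This space contains
$\delta x_0^{j-g}\neq0$. By corollary \ref{basic} $3)$ the same
conclusions hold for all $u\equiv-j\eta$.
\end{proof}

\begin{Cor}\label{gldim}
If $u$ is dominant, then $\cU_u$ and $\cU_{u+\eta}$ are Morita equivalent.
If $u$ is not singular, then $\cU_u$ has global dimension at most $3r$.
\end{Cor}
\begin{proof}
The first statement follows from $\cC_u\simeq\cC_{u+\eta}$. For the
second, theorem \ref{noeth} and corollary \ref{basic} $4)$ allow us to
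assume that $u$ is dominant. Let $V$ be an intersection of charts of a
standard cover, and put $O=\cO(V)$, $H=\cH_u(V)$. We first show that $H$
has global dimension at most $2r$. We use the Coxeter complex, as is done
for Hecke algebras in \cite{OS}.

For a set $J$ of simple reflections let $H_J\subset H$ be the subring
supported on the parabolic subgroup $\Wa_J$. Filter $H$ by length. By
lemma \ref{bruhat} the associated graded object is a sum of invertible
$O$-bimodules $L_\sigma$, and
$L_\sigma\otimes_OL_{\sigma'}\cong L_{\sigma\sigma'}$ when lengths add. So
the right $H_J$-module $H$ is filtered by the projective modules
$L_\sigma\otimes_OH_J$, with $\sigma$ shortest in $\sigma\Wa_J$. For an
$H$-module $M$ form the complex
\[
0\to H\otimes_OM\to\bigoplus_{|J|=1}H\otimes_{H_J}M\to\dots\to
\bigoplus_{|J|=r}H\otimes_{H_J}M\to M\to0,
\]
whose maps are alternating sums of the natural surjections. Consider its
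associated graded complex. The summand for $\sigma$ is
$L_\sigma\otimes_OM$ tensored with the complex of all subsets of
$\{s\text{ simple}:\sigma s>\sigma\}$. That set is non-empty, since $\Wa$
is infinite. So the complex is exact.

Suppose that $M$ is projective over $O$ and $|J|\leq r$. Take a surjection
onto $M$ from a free $H_J$-module, and split it over $O$. Average the
splitting over the finite group of elements $\gamma_\sigma\sigma$,
$\sigma\in\Wa_J$. Every element of $H_J$ has a non-zero $O$-multiple in
the $O$-span of this group, and the free module has no $O$-torsion. So the
averaged splitting is $H_J$-linear, and $M$ is projective over $H_J$. The
complex is then a projective resolution of $M$ of length $r$. Since $H$ is
projective over $O$, and $O$ has global dimension at most $r$, the bound
$2r$ follows.

By theorem \ref{loc} the functor $He_+\otimes_{\cU_u}(\ )$ is identified
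with $M\mapsto M(V)$, so it is exact. Its right adjoint $L\mapsto e_+L$
therefore preserves injectives, and it is exact too. Hence, for
$M\in\cC_u$, the $\cU_u$-module $e_+M(V)$ has injective dimension at most
$2r$. By theorem \ref{loc} $1)$, the invariant part of the \v Cech complex
is a resolution of $\Gamma(M)$ of length $r$ by sums of such modules.
Every $\cU_u$-module is of the form $\Gamma(M)$, so it has injective
dimension at most $3r$.
\end{proof}

\begin{thebibliography}{GKV}
\bibitem[AV]{AV} M. Artin, M. Van den Bergh, Twisted homogeneous
coordinate rings, J. Algebra 133 (1990).
\bibitem[BK]{BK} E. Backelin, K. Kremnizer, Quantum flag varieties,
equivariant quantum $\cD$-modules, and localization of quantum groups,
Adv. Math. 203 (2006).
\bibitem[BB]{BB} A. Beilinson, J. Bernstein, Localisation de
$\mathfrak g$-modules, C. R. Acad. Sci. Paris 292 (1981).
\bibitem[BD]{BD} A. Belavin, V. Drinfeld, Solutions of the classical
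Yang--Baxter equation for simple Lie algebras, Funct. Anal. Appl. 16
(1982).
\bibitem[BS]{BS} J. Bernstein, O. Schwarzman, Chevalley's theorem for
complex crystallographic Coxeter groups, Funct. Anal. Appl. 12 (1978).
\bibitem[Ch]{Ch} D. Chan, Twisted multi-homogeneous coordinate rings,
J. Algebra 223 (2000).
\bibitem[ER]{ER} K. El Haloui, D. Rumynin, D-modules and projective
stacks, arXiv:1507.04999.
\bibitem[GKV]{GKV} V. Ginzburg, M. Kapranov, E. Vasserot, Residue
construction of Hecke algebras, Adv. Math. 128 (1997).
\bibitem[H]{H} K. Hasegawa, Ruijsenaars' commuting difference operators as
commuting transfer matrices, Comm. Math. Phys. 187 (1997),
arXiv:q-alg/9512029.
\bibitem[K]{K} Y. Komori, Theta functions associated with the affine root
systems and the elliptic Ruijsenaars operators, arXiv:math/9910003.
\bibitem[KK]{KK} B. Kostant, S. Kumar, The nil Hecke ring and cohomology
of $G/P$ for a Kac--Moody group $G$, Adv. Math. 62 (1986).
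\bibitem[La]{La} R. Lazarsfeld, Positivity in algebraic geometry I,
Springer, 2004.
\bibitem[Lo]{Lo} E. Looijenga, Root systems and elliptic curves, Invent.
Math. 38 (1976).
\bibitem[LR]{LR} V. Lunts, A. Rosenberg, Localization for quantum groups,
Selecta Math. 5 (1999).
\bibitem[OS]{OS} R. Ollivier, P. Schneider, Pro-$p$ Iwahori--Hecke
algebras are Gorenstein, J. Inst. Math. Jussieu 13 (2014).
\bibitem[R]{R} E. Rains, Elliptic double affine Hecke algebras, SIGMA 16
(2020), 111, arXiv:1709.02989.
\bibitem[RR]{RR} E. Rains, S. Ruijsenaars, Difference operators of
Sklyanin and van Diejen type, arXiv:1203.0042.
\bibitem[Sk]{Sk} E. Sklyanin, Some algebraic structures connected with the
Yang--Baxter equation. Representations of quantum algebras, Funct. Anal.
Appl. 17 (1983).
\bibitem[SS]{SS} S. P. Smith, J. Staniszkis, Irreducible representations
of the 4-dimensional Sklyanin algebra at points of infinite order,
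J. Algebra 160 (1993).
\bibitem[SV]{SV} S. P. Smith, M. Van den Bergh, Noncommutative quadric
surfaces, J. Noncommut. Geom. 7 (2013).
\bibitem[T]{T} T. Tanisaki, The Beilinson--Bernstein correspondence for
quantized enveloping algebras, Math. Z. 250 (2005).
\bibitem[V1]{V1} M. Van den Bergh, Differential operators on
semi-invariants for tori and weighted projective spaces, Lecture Notes in
Math. 1478, Springer, 1991.
\bibitem[V2]{V2} M. Van den Bergh, A translation principle for the
four-dimensional Sklyanin algebras, J. Algebra 184 (1996).
\end{thebibliography}
\end{document}
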